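# Intersections of nonlinear regular Cantor sets and level sets of differentiable real maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Furstenberg's intersection bound for nonlinear expanding maps of the line. It holds for all compact invariant subsets and all $C^1$ changes of coordinates, for an open and dense set of pairs of smooth regular Cantor sets and for several explicit classes. In particular, continued fractions with bounded partial quotients are transverse to expansions in any integer base.

## I. Introduction

Moreira [Mo] proved that $HD(f(K\times K'))=\min\{1,HD(K)+HD(K')\}$ when $K,K'$ are regular Cantor sets, $K$ is $C^2$ and non essentially affine, and $f$ is a $C^1$ function with non-zero partial derivatives. Such a formula controls the typical level set of $f$. The finer problem, raised by Furstenberg [Fu] for multiplication by $p$ and by $q$, is to control every level set.

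Call the pair $(K,K')$ *transverse* if
$$\overline{\dim}_B\big(A\cap\phi(A')\big)\le\max\{0,\ HD(A)+HD(A')-1\}$$
for all compact invariant sets $A\subset K$, $A'\subset K'$ and every $C^1$ diffeomorphism $\phi$ of $\mathbb R$. The terms in the next statement are defined in 1.1 and 1.2.

**Theorem 1.** *A pair $(K,K')$ of $C^\infty$ regular Cantor sets is transverse in each of the following cases.*

*(a) $K$ is totally non-affine and $K'$ is affine, or $K$ is totally non-projective and $K'$ is projective.*

*(b) The limit geometries of $K$ and $K'$ do not osculate.*

*(c) The pair belongs to a certain open and dense subset of the space of pairs with any given combinatorics.*

*(d) $K,K'$ are the limit sets of Schottky groups $\Gamma,\Gamma'\subset PSL_2(\mathbb R)$ with algebraic entries, and $\Gamma\cap X^{-1}\Gamma'X$ is trivial or cyclic for every $X\in PGL_2(\mathbb R)$.*

**Remark.** The example $K=K'$, $\phi=\mathrm{id}$ shows that nonlinearity of one factor is not enough here. Cases (a)–(c) involve no Diophantine condition. For analytic sets, (b) says that one intersection of excessive dimension forces an exact functional equation between limit geometries of $K$ and $K'$. When $HD(K)+HD(K')\le1$, the condition on intersections in (d) is also necessary, since a non-cyclic subgroup has a limit set of positive dimension.

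Let $G(x)=1/x \bmod 1$ and $T_b(x)=bx\bmod 1$, where $b\ge2$ is an integer.

**Corollary 1.** *Let $A\subset(0,1)$ be a compact $G$-invariant set of irrational numbers and $B$ a closed $T_b$-invariant set. For every $C^1$ diffeomorphism $\phi$,*
$$\overline{\dim}_B(A\cap\phi(B))\le\max\{0,HD(A)+HD(B)-1\}.$$
*Moreover, outside a set of Hausdorff dimension zero, every badly approximable $x\in(0,1)$ satisfies*
$$HD\big(\overline{\{G^nx\}}\big)+HD\big(\overline{\{T_b^nx\}}\big)\ge1 .$$

For example, the points of the middle-third Cantor set with all partial quotients in $\{1,2\}$ form a set of dimension at most $0.163$. We also get the dimension formula for arbitrary invariant sets, in a stronger form.

**Corollary 2.** *In the cases of Theorem 1, let $A\subset K$, $A'\subset K'$ be compact invariant sets of dimensions $d,d'$. Let $f$ be $C^1$ near $A\times A'$, with non-vanishing partial derivatives. Then every $E\subset A\times A'$ satisfies*
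$$HD(f(E))\ge HD(E)-\max\{0,d+d'-1\}.$$
*In particular $HD(f(A\times A'))=\min\{1,d+d'\}$, and if $d+d'\le1$ then $f$ preserves the dimension of every subset of $A\times A'$.*

Formulas for images are due to Moreira, to Peres and Shmerkin [PS], and to Hochman and Shmerkin [HS]. Algom, Rodriguez Hertz and Wang [ARW] recently proved absolute continuity of nonlinear convolutions. These results do not bound individual level sets. Furstenberg's conjecture, which concerns linear maps, was proved by Shmerkin [Sh] and Wu [Wu]; see also [Au], and [JLLW] for recent work on self-similar sets. We do not reprove the linear case, and we know of no earlier proof of the bound in the cases above.

Two tools of the linear theory are missing here. The relative scale of the two sets need not equidistribute along a given level set, and the projected measures are not convolutions. Instead we maximize an entropy functional over all measures on the product. A maximizer is forced to make its first digits almost independent of the later ones, and this supplies a convolution at most scales. The outcome is Theorem 2, valid for every pair: an excessive slice must come from super-exponentially close tangencies.

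The functional is an entropy version of the $L^q$ spectrum in [Sh], and working at its points of differentiability is Shmerkin's idea. The main outside tool is Hochman's inverse theorem [Ho]. Linearization of nonlinear convolutions appears in [HSo], [Ra] and, for $L^q$ spectra, [Us]. Bárány, Kolossváry and Troscheit [BKT] deduce exponential separation of a single analytic system from a condition like our total non-affinity.

## 1 - Basic definitions

### 1.1 - Regular Cantor sets

Take a finite strongly connected directed graph and disjoint compact intervals $I(a)\subset\mathbb R$ indexed by its vertices. For each edge $e$ from $a$ to $b$, take a $C^\infty$ embedding $f_e:I(b)\to I(a)$. The images of the edges leaving a vertex must have disjoint interiors.

A *word* is a finite path $w=e_1\cdots e_n$. Put $f_w=f_{e_1}\circ\dots\circ f_{e_n}$ and let $I(w)$ be its image. We require $\sup|Df_w|$ to decay exponentially in $n$. Each infinite path then codes a point, and these points form the *regular Cantor set* $K$. Since the intervals may touch, $K$ is allowed to be an interval, as it is for $T_b$. We call $K$ *affine* or *projective* if all the $f_e$ are affine or Möbius maps.

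An *invariant set* is the set of points coded by a non-empty closed set of paths which the shift maps into itself. Its Hausdorff and box dimensions agree [Fa], [GP].

In Theorem 1(c) the graphs and the intervals $I(a)$ are fixed, $|Df_e|<1$, and the topology is the $C^\infty$ topology. Primes always refer to the second set.

### 1.2 - Limit geometries

A *past* is a path $\theta=(\dots,e_{-2},e_{-1})$ ending at a vertex $a$. Compose $f_{e_{-n}\cdots e_{-1}}$ on the left with the affine map which makes it an increasing diffeomorphism of $I(a)$. These maps converge in $C^\infty$ to the *limit geometry* $k^\theta$, which depends continuously on $\theta$ and on the $f_e$ [Su], [MY]. The maps $k^{\theta w}$ and $k^\theta\circ f_w$ differ by an affine map on the left.

Write $\mathcal Nu=D\log|Du|$, and let $\mathcal Su$ be the Schwarzian derivative. With $x_0=x$ and $x_j=f_{e_{-j}}(x_{j-1})$,
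$$\mathcal Nk^\theta(x)=\sum_{j\ge1}\mathcal Nf_{e_{-j}}(x_{j-1})\,\frac{dx_{j-1}}{dx}.\tag{1}$$

The set $K$ is *totally non-affine* if, for all pasts $\theta,\tilde\theta$ ending at the same vertex with different last edges, $\mathcal Nk^\theta-\mathcal Nk^{\tilde\theta}$ does not vanish to infinite order at any point of $K$. It is *totally non-projective* if the same holds with $\mathcal S$ in place of $\mathcal N$.

For $s\ne0$ put $\pi_{\theta,\theta',s}(x,x')=k^\theta(x)-sk'^{\theta'}(x')$. The limit geometries of $K$ and $K'$ *osculate* if, for some point of $K\times K'$, the level curves of two functions $\pi_{\theta,\theta',s}$ and $\pi_{\tilde\theta,\tilde\theta',\tilde s}$ through this point have contact of infinite order, where $\theta,\tilde\theta$ or $\theta',\tilde\theta'$ have different last edges.

### 1.3 - Configurations and renormalization

Fix invariant sets $A\subset K$, $A'\subset K'$, of dimensions $d,d'$. Let $c_0>0$ be a lower bound for all the ratios $|k^\theta(I(e))|/|I(a)|$, in both systems.

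A *chart* is a map $u=\alpha k^\theta+\text{const}$ whose image has length in $[c_0,1]$. A word $w$ has *level $n$* for $u$ if $|u(I(w))|\le2^{-n}$ and no proper prefix has this property. Then $2^nu\circ f_w$ is again a chart. Its words of level $m$ are exactly the continuations of $w$ to level $n+m$.

A *configuration* is a pair of charts $c=(u,u')$, and $\pi_c(x,x')=u(x)-u'(x')$. Let $Z_c$ be the set of pairs of paths from the codings of $A$ and $A'$ which start at the vertices of $c$. We regard functions of points also as functions on $Z_c$.

A *rectangle of level $n$* is a pair $Q=(w,w')$ of words of level $n$ which begins some element of $Z_c$. Its renormalization is
$$c_Q=(u_Q,u'_Q)=(2^nu\circ f_w,\ 2^nu'\circ f'_{w'}).$$
If $z=Qy\in Z_c$, then $y\in Z_{c_Q}$ by invariance, and
$$\pi_{c_Q}(y)=2^n\pi_c(z).\tag{2}$$

Bounded distortion gives the following facts, uniformly in $c$.

**(R1)** A rectangle of level $n$ has sides comparable to $2^{-n}$. It meets $O(1)$ rectangles of level $n$ of any other configuration. The number of rectangles of level $n$ is $O(4^n)$, and is at most $2^{(d+d'+o(1))n}$.

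**(R2)** Among the rectangles of level $n$ which meet a strip $|\pi_c-t|=O(2^{-n})$, only $O(1)$ lie over a given interval of length $2^{-n}$ of the first axis.

### 1.4 - Entropy

Logarithms are to base 2. We write $H$ for Shannon entropy and $\mathbb I$ for mutual information. For a measure $\mu$ on $\mathbb R$, $H(\mu,m)$ is its entropy for the dyadic partition into intervals of length $2^{-m}$, and $H(\mu,i+l\,|\,i)=H(\mu,i+l)-H(\mu,i)$. If the support has diameter at most 2, telescoping gives
$$H(\mu,m)=\frac1l\sum_{0\le i<m}H(\mu,i+l\,|\,i)+O(l).\tag{3}$$

We use [Ho, Theorem 2.7], rescaled and averaged over the components of each level.

**Inverse theorem.** *Given $\varepsilon>0$ and $l\ge1$, there is $\delta_0>0$ such that the following holds for large $m$. Let $\mu,\nu$ be probability measures with supports of diameter at most 2, and suppose $H(\nu*\mu,m)<H(\mu,m)+\delta_0m$. Then all but $\varepsilon m$ of the integers $0\le i<m$ satisfy*
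$$H(\mu,i+l\,|\,i)\ge(1-2\varepsilon)l\quad\text{or}\quad H(\nu,i+l\,|\,i)\le2\varepsilon l .$$

## 2 - The slice exponent and the tangency exponent

**2.1** - Let $N_n$ be the maximum, over configurations $c$ and dyadic intervals $J$ of length $2^{-n}$, of the number of rectangles of level $n$ containing some $z\in Z_c$ with $\pi_c(z)\in J$. By (2), $N_{n+m}\le N_nN_m$. The *slice exponent* is
$$\sigma^*=\lim_n\tfrac1n\log N_n .$$

**Lemma 1.** *Let $f$ be $C^1$ near $A\times A'$, with non-vanishing partial derivatives, and let $\varepsilon>0$. Then $\{z\in A\times A':|f(z)-t|\le\delta\}$ is covered by $O(\delta^{-\sigma^*-\varepsilon})$ squares of side $\delta$, uniformly in $t\in\mathbb R$ and $0<\delta<1$.*

**Proof.** First let $\pi=\alpha u-\alpha'u'$, where $(u,u')$ is a configuration and $|\alpha|,|\alpha'|\in[1/R,R]$. Choose $j$ with $2^{-j}\le c_0/R$. Cut the first coordinate according to the shortest words with $|\alpha u(I(w))|\le2^{-j}$, and the second likewise. This gives $O_R(1)$ pieces, and on each of them $2^j\pi$ renormalizes to some $\pi_c$. So a strip $|\pi-t|\le2^{1-m}$ meets $O_R(N_m)$ rectangles of level $m$.

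Now fix a configuration $(u,u')$ on each pair of intervals, and write $f=F\circ(u\times u')$. On a rectangle $Q=(w,w')$ of level $n$, the function $2^nf\circ(f_w\times f'_{w'})$ differs from some $\alpha u_Q-\alpha'u'_Q+\text{const}$ by an amount which tends to zero uniformly as $n\to\infty$. Here $\alpha,-\alpha'$ are partial derivatives of $F$, so $R$ depends only on $f$.

Thus, for fixed $m$ and large $n$, each rectangle of level $n$ contains $O_R(N_m)$ rectangles of level $n+m$ which meet $\{|f-t|\le2^{-n-m}\}$. Choose $m$ so that this number is at most $2^{(\sigma^*+\varepsilon)m}$, and iterate. ∎

**2.2** - For $y=(x,x')$, let $j^r_c(y)=(D\ell(x),\dots,D^r\ell(x))$, where the graph of $\ell$ is the level curve of $\pi_c$ through $y$. This vector is computed by implicit differentiation, so it is defined at boundary points too.

Two rectangles $Q,\tilde Q$ of level $n$ for $c$ are *$(r,C)$-tangent over $t$* if they end at the same pair of vertices and some $y\in Z_{c_Q}$ satisfies
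$$\max\big\{|\pi_{c_Q}(y)-t|,\ |\pi_{c_{\tilde Q}}(y)-t|,\ \|j^r_{c_Q}(y)-j^r_{c_{\tilde Q}}(y)\|\big\}\le2^{-Cn}.$$
Let $M_n(r,C)$ be the maximum, over $c,t,Q$, of the number of such $\tilde Q$. The *tangency exponent* is
$$\rho=\inf_{r,C\in\mathbb N}\ \liminf_n\tfrac1n\log M_n(r,C).$$

**Theorem 2.** *For all $C^\infty$ regular Cantor sets and all invariant sets $A,A'$, we have $\sigma^*=\max\{d+d'-1,\ \rho\}$.*

The inequality $\ge$ follows from the pigeonhole principle and from $M_n=O(N_n)$. Sections 3 and 4 prove the other one.

## 3 - Dimension estimates - extremal measures

**3.1** - Let $\eta$ be a probability measure on $Z_c$, and let $z$ have law $\eta$. Denote by $Q_n$ its rectangle of level $n$, and by $Y_n$ the dyadic interval of length $2^{-n}$ containing $\pi_c(z)$. Note that $H(Y_n|Q_n)\le\log3$. For $q>0$ put
$$\Phi_n(c,\eta)=H(Q_n)+q\,H(Q_n|Y_n).$$
Let $\eta_Q$ be the law of $y$ given that $z=Qy$. The chain rule, the inequality $H(Q_n|Y_{n+m})\le H(Q_n|Y_n)$ and (2) give
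$$\Phi_{n+m}(c,\eta)\le\Phi_n(c,\eta)+\mathbb E\,\Phi_m(c_{Q_n},\eta_{Q_n}).\tag{4}$$
Hence $\Phi_n^*=\sup_{c,\eta}\Phi_n(c,\eta)$ is subadditive, and
$$P(q)=\lim_n\Phi_n^*/n=\inf_n\Phi^*_n/n$$
is a convex function of $q$. Since $\sup H(Q_n|Y_n)=\log N_n$, we have $q\sigma^*\le P(q)\le d+d'+q\sigma^*$. Therefore $P'(q)$ increases to $\sigma^*$ as $q\to\infty$.

Fix a point $q$ where $P$ is differentiable, and put
$$P=P(q),\qquad\sigma=P'(q),\qquad h=P-q\sigma,\qquad\beta=h-\sigma .$$
Constants may now depend on $q$. The *deficiency* of $(c,\eta)$ is
$$\Delta_n(c,\eta)=(\Phi_n^*-\Phi_n(c,\eta))/n\ge0 .$$

**Lemma 2.** *As $n\to\infty$ and $\Delta_n(c,\eta)\to0$, we have, uniformly,*
$$\tfrac1nH(Q_n|Y_n)\to\sigma,\qquad\tfrac1nH(Q_n)\to h,\qquad\tfrac1nH(Y_n)\to\beta .$$
*In particular $h\le d+d'$ and $0\le\beta\le1$.*

**Proof.** For fixed $0<\tau<q$, the definition of $P(q\pm\tau)$ gives
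$$\Phi_n(c,\eta)\pm\tau H(Q_n|Y_n)\le nP(q\pm\tau)+o(n),$$
while $\Phi_n(c,\eta)=nP+o(n)$. Divide by $n\tau$, and let $n\to\infty$ and then $\tau\to0$. This gives the first limit. The second follows from the definition of $\Phi_n$, and the third from $H(Y_n)=H(Q_n)-H(Q_n|Y_n)+O(1)$. ∎

The three normalized entropies are bounded. So, by Markov's inequality, for random pairs $(c,\eta)$ with $\mathbb E\Delta_n\to0$ the same limits hold in mean.

**3.2** - Apply (4) along each residue class modulo $l$ and average over the classes. We obtain
$$\frac1m\sum_{0\le i<m}\mathbb E\,\Delta_l(c_{Q_i},\eta_{Q_i})\le\Delta_m(c,\eta)+\Big(\frac{\Phi_l^*}l-P\Big)+O(l/m).\tag{5}$$

**Lemma 3.** *Suppose $\beta<1$, and let $0<\kappa<1$. There is $\delta>0$ such that the following holds for large $m$. Let $\Delta_m(c,\eta)\le\delta$, and let $\mu$ be the image of $\eta$ under $\pi_c$. If $\nu$ is a probability measure on a unit interval with $H(\nu,m)\ge\kappa m$, then $H(\nu*\mu,m)\ge(\beta+\delta)m$.*

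**Proof.** Put $\varepsilon=\kappa(1-\beta)/100$. We have
$$H(\mu,i+l\,|\,i)=H(Y_{i+l}|Y_i)\ge H(Y_{i+l}|Q_i)-\log3 .$$
By (2), $H(Y_{i+l}|Q_i)$ is the mean of the entropy $H(Y_l)$ of the pair $(c_{Q_i},\eta_{Q_i})$. By (5) and Lemma 2, we can fix $l$ so that, for small $\delta$ and large $m$,
$$\frac1m\sum_{0\le i<m}\Big(\beta-\frac1lH(\mu,i+l\,|\,i)\Big)^+\le\varepsilon .\tag{6}$$
Let $\delta_0$ be given by the inverse theorem for $\varepsilon$ and $l$. Decreasing $\delta$, we may assume that $\delta\le\delta_0/2$ and that $|H(\mu,m)/m-\beta|\le\min\{\varepsilon,\delta_0/2\}$.

If the conclusion fails, the inverse theorem applies. By (3) for $\nu$, its first alternative holds for at least $\kappa m/2$ values of $i$. Then (3) for $\mu$ and (6) give
$$H(\mu,m)/m\ge\beta+\tfrac\kappa2(1-2\varepsilon-\beta)-\varepsilon-O(l/m)>\beta+\varepsilon,$$
a contradiction. ∎

## 4 - Dimension estimates - from large slices to tangencies

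**4.1** - Fix integers $1\le C_0<C_1$. For each $n$ put $L_0=C_0n$ and $L=C_1n$, and choose $(c,\eta)$ with $\Delta_{n+L}(c,\eta)\le1/n$. Write the random point as $z=Qy$ with $Q=Q_n$. Put $V_i=Y_{n+i}$; after rescaling, this is the dyadic interval of length $2^{-i}$ containing $\pi_{c_Q}(y)$.

We need to describe the tail $y$ with almost no reference to $Q$. By compactness, for each $M$ the configurations can be divided into finitely many classes so that, within a class, the domains agree and the derivatives of the charts differ by at most $2^{-M}$. Let $M=M(n)\to\infty$ so slowly that there are $2^{o(n)}$ classes, and choose a representative in each.

Let $\bar c$ be the representative of the class of $c_Q$. Let $R_i$ be the pair formed by $\bar c$ and the rectangle of level $i$ for $\bar c$ containing $y$. Then $H(R_0)=o(n)$, and
$$\pi_{c_Q}-\pi_{\bar c}\ \text{ varies by }O(2^{-i-M})\text{ on }R_i .\tag{7}$$

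**Proposition 1.** *If $\beta<1$, then as $n\to\infty$,*

*(i) $H(Q_{n+L_0}\,|\,Q,V_L)\ge\sigma L_0-o(n)$;*

*(ii) $H(Q\,|\,V_L,R_L)\ge\sigma n-o(n)$.*

Part (ii) is the main point. It says that many different beginnings $Q$ can be attached to one tail without changing the projection, even at the much smaller scale $2^{-n-L}$.

### 4.2 - Proof of Proposition 1

**4.2.1 - Beginnings and tails are extremal.** Split (4) at $j=n$ or $j=n+L_0$. Each term is at most $P$ times its length plus $o(n)$, while their sum is at least $(n+L)P-o(n)$. So $\Delta_j(c,\eta)\to0$ and $\mathbb E\Delta_{n+L-j}(c_{Q_j},\eta_{Q_j})\to0$. Lemma 2 gives
$$H(Q|V_0)=\sigma n+o(n),\qquad H(V_L|V_0)=\beta L+o(n),\tag{8}$$
and also
$$H(Q_{n+L}|V_L)=\sigma(n+L)+o(n),\qquad H(Q_{n+L}|Q_{n+L_0},V_L)=\sigma(L-L_0)+o(n).$$
Since $H(Q|V_L)\le H(Q|V_0)$, the chain rule proves (i).

**4.2.2 - The beginning is almost independent of the tail.** Fix $m$, and take $n$ so large that $M\ge m$. Write $\operatorname{av}$ for the average over $0\le i<L$. Write $o_m(1)$ for a quantity whose absolute value has an upper limit in $n$ that tends to zero as $m\to\infty$.

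Let $c_i$ be the renormalization of $\bar c$ by $R_i$. Let $\eta_i$ be the law, given $R_i$ alone, of the part of $y$ which follows $R_i$. Put $\mathbb I_i=\mathbb I(Q;R_{i+m}|R_i)$.

By (R1), given $Q$, the variables $Q_{n+L}$ and $R_L$ determine each other up to $O(1)$ choices. So (4), followed by the chain rule along residue classes modulo $m$, gives
$$LP-o(n)\le\frac1m\sum_{0\le i<L}\Big[H(R_{i+m}|Q,R_i)+qH(R_{i+m}|Q,R_i,V_{i+m})\Big]+O(m).$$
Let $W_{i+m}$ be the dyadic interval of length $2^{-i-m}$ containing $\pi_{\bar c}(y)$. By (7), $(Q,R_i,V_{i+m})$ determines it up to $O(1)$ choices. Hence the bracket is at most
$$H(R_{i+m}|R_i)-\mathbb I_i+qH(R_{i+m}|R_i,W_{i+m})+O(1)=\Phi_m^*-m\,\mathbb E\Delta_m(c_i,\eta_i)-\mathbb I_i+O(1).$$
Since $\Phi_m^*/m\to P$, we conclude that
$$\operatorname{av}\mathbb E\Delta_m(c_i,\eta_i)=o_m(1),\qquad\tfrac1m\operatorname{av}\mathbb I_i=o_m(1).\tag{9}$$

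On the other hand $\mathbb I_i=\mathbb I(Q;R_{i+m})-\mathbb I(Q;R_i)$, so telescoping gives
$$\tfrac1m\operatorname{av}\mathbb I_i=\tfrac1L\mathbb I(Q;R_L)+o(1)\qquad(n\to\infty).$$
The main term on the right does not depend on $m$. Therefore (9) improves to
$$\mathbb I(Q;R_L)=o(n),\qquad\operatorname{av}\mathbb I_i\to0\ \text{ for each fixed }m.\tag{10}$$

**4.2.3 - A convolution at most scales.** Choose a base point $y_i$ in each rectangle $R_i$, and put
$$T=2^i\big(\pi_{c_Q}(y_i)-\pi_{\bar c}(y_i)\big),\qquad X=2^i\pi_{\bar c}(y).$$
Thus $T$ is a function of $(Q,R_i)$. Given $R_i$, the law of $X$ is the image $\mu_i$ of $\eta_i$ under $\pi_{c_i}$. By (7),
$$2^i\pi_{c_Q}(y)=T+X+O(2^{-m}).\tag{11}$$
Let $F=(R_i,\lfloor T\rfloor)$, and let $\nu_i$ be the law of $T$ given $F$. Let $\hat T=2^{-m}\lfloor2^mT\rfloor$. Let $\hat X$ be a multiple of $2^{-m}$, determined by $R_{i+m}$, within $O(2^{-m})$ of $X$. Since $F$ determines $V_i$ up to $O(1)$ choices,
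$$H(V_{i+m}|V_i)\ge H(\hat T+\hat X\,|\,F)-O(1).$$

Compare the law of $(\hat T,R_{i+m})$ given $F$ with the product of the law of $\hat T$ given $F$ and the law of $R_{i+m}$ given $R_i$. The relative entropy has mean $\mathbb I(\hat T;R_{i+m}|R_i)\le\mathbb I_i$. By (10) and Pinsker's inequality, the total variation distance tends to zero on average.

Given $F$, the sum $\hat T+\hat X$ takes $O(2^m)$ values, and $m$ is fixed. So its entropy is asymptotically the same under both laws. Using (8) and telescoping, we get
$$\beta+o(1)=\tfrac1m\operatorname{av}H(V_{i+m}|V_i)\ge\tfrac1m\operatorname{av}\mathbb E\,H(\nu_i*\mu_i,m)-o_m(1).\tag{12}$$

Fix $0<\kappa<1$, and let $\delta$ be given by Lemma 3. We always have $H(\nu_i*\mu_i,m)\ge H(\mu_i,m)-O(1)$. By (9) and Lemma 2,
$$\operatorname{av}\mathbb E\,\big|\tfrac1mH(\mu_i,m)-\beta\big|=o_m(1),\qquad\operatorname{av}\mathbb P\big(\Delta_m(c_i,\eta_i)>\delta\big)=o_m(1).$$
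Thus Lemma 3 and (12) give
$$\delta\cdot\operatorname{av}\mathbb P\big(H(\nu_i,m)\ge\kappa m\big)=o_m(1).$$
As $\kappa$ is arbitrary and $H(\nu_i,m)\le m$, it follows that
$$\tfrac1m\operatorname{av}H(\hat T|F)=o_m(1).\tag{13}$$

**4.2.4 - End of the proof.** Given $R_{i+m}$, (11) shows that $V_i$ determines $\lfloor T\rfloor$, and $\hat T$ determines $V_{i+m}$, each up to $O(1)$ choices. Hence
$$H(V_{i+m}|V_i,R_{i+m})\le H(\hat T|F)+O(1).$$
Sum along residue classes modulo $m$ and use (13). We get $H(V_L|V_0,R_L)/L=o_m(1)$. The left side does not depend on $m$, so $H(V_L|V_0,R_L)=o(n)$. Finally,
$$H(Q|V_L,R_L)\ge H(Q|V_0)-\mathbb I(Q;R_L|V_0)-H(V_L|V_0,R_L),$$
and $\mathbb I(Q;R_L|V_0)\le\mathbb I(Q;R_L)+\log3$. Now (8) and (10) give (ii). ∎

### 4.3 - Proof of Theorem 2

Suppose first that $\beta<1$. Fix $r,C\in\mathbb N$ and a large integer $C_0$. Apply Proposition 1 with
$$L=rL_0+(C+1)n.$$
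Let $t$ be the left endpoint of the interval of length $2^{-L}$ given by $V_L$. Call a rectangle $\tilde Q$ *compatible* with $(V_L,R_L)$ if it is a value of $Q$ with positive probability given these variables. Let $E$ be the event that some compatible $\tilde Q$ is not $(r,C)$-tangent to $Q$ over $t$.

Given $(V_L,R_L)$, there are at most $N_n$ possibilities for $Q$, and at most $M_n(r,C)$ outside $E$. So (ii) gives
$$\sigma n-o(n)\le\mathbb P(E)\log N_n+\log M_n(r,C).\tag{14}$$

We claim that on $E$, given $(Q,V_L)$, there are only $O(2^{(C+3)n})$ possibilities for $Q_{n+L_0}$. There are $O(4^n)$ choices of $\tilde Q$; fix one which is not tangent to $Q$ over $t$. Since $R_L$ has diameter $O(2^{-L})$, each corresponding value of $Q_{n+L_0}$ provides a tail $y$ with
$$|\pi_{c_Q}(y)-t|+|\pi_{c_{\tilde Q}}(y)-t|=O(2^{-L}).$$

Suppose that the number of these values exceeds a large multiple of $2^{(C+1)n}$. By (R2), we can select $r+1$ such tails $y_0,\dots,y_r$ whose first coordinates $x_0,\dots,x_r$ are $2^{-L_0}$-separated and lie in an interval of length $2^{-(C+1)n}$.

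Let $\ell,\tilde\ell$ be the functions whose graphs are the level curves of $\pi_{c_Q},\pi_{c_{\tilde Q}}$ through $y_0$. If necessary, extend the inverses of the charts of the second coordinate, with uniform $C^{r+1}$ bounds, so that both are defined between the $x_j$. Then $\psi=\ell-\tilde\ell$ is $O(2^{-L})$ at each $x_j$.

Its divided differences of order at most $r$ are therefore $O(2^{rL_0-L})=O(2^{-(C+1)n})$. By the mean value theorem and the bound on $\|\psi\|_{C^{r+1}}$, we get $D^j\psi(x_0)=O(2^{-(C+1)n})$ for $1\le j\le r$. For large $n$ this makes $\tilde Q$ tangent to $Q$ over $t$, a contradiction. The claim follows.

Outside $E$ there are at most $N_{L_0}$ possibilities for $Q_{n+L_0}$, given $(Q,V_L)$. So (i) gives
$$\sigma L_0-o(n)\le(1-\mathbb P(E))\log N_{L_0}+(C+3)n.\tag{15}$$
Divide (14) by $n$ and (15) by $L_0$, and add:
$$2\sigma\le\sigma^*+\frac{C+3}{C_0}+\liminf_n\tfrac1n\log M_n(r,C).$$
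Letting $C_0\to\infty$ and taking the infimum over $r,C$, we find $2\sigma-\sigma^*\le\rho$.

If instead $\beta=1$, then $2\sigma-\sigma^*\le\sigma=h-1\le d+d'-1$. In both cases $2P'(q)-\sigma^*\le\max\{d+d'-1,\rho\}$. Let $q\to\infty$ through points of differentiability. ∎

## 5 - The main results

It remains to show that $\rho=0$ in the cases of Theorem 1. In this section, constants in $2^{O(n)}$ may depend on $r$ but not on $C$.

**Proposition 2.** *In cases (a) and (b), $M_n(r,C)=O(1)$ for suitable $r,C$. In case (b) it suffices to exclude osculation for $|s|,|\tilde s|\in[1/R,R]$, where $R$ can be taken constant on a neighbourhood of the pair.*

**Proof.** Let $\theta,\theta'$ be the pasts of the configuration $c$. Suppose that $\tilde Q=(v,v')$ is tangent to $Q=(w,w')$ over $t$, at the point $y=(x,x')$.

If one of $v,w$ is a suffix of the other, their lengths differ by $O(1)$, because $|I(v)|\asymp|I(w)|$. This leaves $O(1)$ choices of $v$, and by (R2) each leaves $O(1)$ choices of $v'$. We show that the remaining case is impossible for large $n$. In that case the longest common suffix $p$ of $v$ and $w$ is preceded by different edges, and $|Df_p|\gtrsim2^{-n}$.

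*Case (a).* Let $K'$ be affine. By compactness there are $r$ and $\varepsilon_0>0$ with the following property. For any two pasts $\theta_1,\tilde\theta_1$ with the same final vertex and different last edges, and at any point of $K$ in their domain, some derivative of order at most $r-2$ of
$$g=\mathcal Nk^{\theta_1}-\mathcal Nk^{\tilde\theta_1}$$
has absolute value at least $\varepsilon_0$.

The charts of $K'$ are affine, so every level curve $\ell$ of $\pi_{c_Q}$ satisfies $\mathcal N\ell=\mathcal Nk^{\theta w}$, and likewise for $\tilde Q$. Write $\theta w=\theta_1p$ and $\theta v=\tilde\theta_1p$. Then
$$\mathcal Nk^{\theta w}-\mathcal Nk^{\theta v}=(g\circ f_p)\,Df_p .$$
By tangency, the derivatives of the left side at $x$ are $O(2^{-Cn})$ up to order $r-2$. Those of $g$ at $f_p(x)\in K$ are therefore at most $2^{O(n)-Cn}$. This is a contradiction if $C$ is large.

If $K'$ is projective, use $\mathcal S$, $(Df_p)^2$ and $r-3$ in place of $\mathcal N$, $Df_p$ and $r-2$.

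*Case (b).* Remove common last edges, one at a time, from the pair $\theta w,\theta v$ or from the pair $\theta'w',\theta'v'$. Call the removed words $b,b'$. Always work in the coordinate for which $\sup|Df_b|$ or $\sup|Df'_{b'}|$ is the larger, and stop when the last edges in that coordinate differ. At the end $b$ is a suffix of $p$, and $|Df_b|\asymp|Df'_{b'}|\gtrsim2^{-n}$.

Up to affine maps on the left, $\pi_{c_Q}$ and $\pi_{c_{\tilde Q}}$ are the compositions of $f_b\times f'_{b'}$ with two functions $\pi_{\theta_1,\theta_1',s}$ and $\pi_{\tilde\theta_1,\tilde\theta_1',\tilde s}$. The pasts have different last edges in at least one coordinate. Also $|s|,|\tilde s|\in[1/R,R]$, where $R$ depends only on $c_0$ and on distortion bounds, which are locally uniform.

The level curves of these two functions through $(f_b(x),f'_{b'}(x'))\in K\times K'$ have $r$-jets within $2^{O(n)-Cn}$ of each other. But by compactness and the absence of osculation, there is an $r$ for which all such pairs of $r$-jets stay a fixed distance apart. For large $C$ this is again a contradiction. ∎

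**Proposition 3.** *For each $R$, an open and dense set of pairs has no osculation with $|s|,|\tilde s|\in[1/R,R]$.*

**Proof.** For an edge $e$ of the first graph, let $\mathcal O_e$ be the set of pairs for which there is no contact of infinite order, at any point of the domain, when $\theta$ ends with $e$, $\tilde\theta$ does not, and $|s|,|\tilde s|\in[1/R,R]$. By compactness $\mathcal O_e$ is open. It suffices to prove that it is dense, since the edges of the second graph are treated symmetrically.

Translate the domain of $f_e$ to $[0,l]$. Fix a large $r$, and replace $f_e$ by
$$f_e(x)+\omega^{1/2-r}\sin(\omega x),\qquad\omega\in(\pi/l)\mathbb N,\quad\omega\to\infty .$$
The image of $f_e$ is unchanged and the perturbation tends to zero in $C^{r-1}$. So it lies in any given $C^\infty$ neighbourhood if $r$, and then $\omega$, are large. Let $0<\lambda_0<\lambda<1$ be strict lower and upper bounds for the absolute values of the derivatives of all branches. Take $r$ so large that $\lambda_0^{-1}\sum_{j\ge1}\lambda^{j(r-1)}\le1/4$.

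Let $i\in\{r,r+1\}$, and differentiate (1) $i-2$ times. The terms containing an $i$-th derivative of a branch are
$$\frac{D^if_{e_{-j}}}{Df_{e_{-j}}}(x_{j-1})\Big(\frac{dx_{j-1}}{dx}\Big)^{i-1},\qquad j\ge1 .$$
The other terms add up to $O(1)$ if $i=r$, and to $O(\omega^{1/2})$ if $i=r+1$.

A level curve $\ell$ of $\pi_{\theta,\theta',s}$ satisfies $\mathcal N\ell=\mathcal Nk^\theta-(\mathcal Nk'^{\theta'}\circ\ell)D\ell$. The $(i-2)$-th derivative of the last term obeys the same two bounds. Hence, uniformly,
$$\omega^{r-i-1/2}D^{i-2}\mathcal N\ell(x)=\mathbf 1_{\{e_{-1}=e\}}\frac{\sin^{(i)}(\omega x)}{Df_e(x)}+\mathcal E+o(1),\qquad|\mathcal E|\le\tfrac14 .$$
At each $x$, one of the two values of $i$ gives $|\sin^{(i)}(\omega x)|>0.7$. Since $|Df_e|<1$, the level curves for $\theta$ and $\tilde\theta$ have different $(r+1)$-jets when $\omega$ is large. ∎

**Proposition 4.** *In case (d), $M_n(2,C)=O(n)$ for large $C$.*

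**Proof.** We use the standard coding by reduced words. Each $f_w$ is the restriction of an element $\gamma_w\in\Gamma$, and $\gamma_w$ determines $w$ once its terminal vertex is fixed. Words of level $n$ have length $O(n)$. All charts are Möbius maps.

Fix $c$, $t$ and $Q=(w,w')$, and suppose some rectangle is tangent to $Q$ over $t$. The curve $\pi_c=2^{-n}t$ is the graph of a Möbius map $\ell$. For each $\tilde Q=(v,v')$ tangent to $Q$, the curve $\pi_{c_{\tilde Q}}=t$ is the graph of $\gamma_{v'}'^{-1}\ell\gamma_v$. All these maps lie in a fixed compact subset of $PGL_2(\mathbb R)$.

A Möbius map is determined by its 2-jet in a locally Lipschitz way. So $\gamma_{v'}'^{-1}\ell\gamma_v$ is within $O(2^{-Cn})$ of $\gamma_{w'}'^{-1}\ell\gamma_w$. Representing all maps by matrices of determinant $\pm1$, we get
$$\big\|\gamma'_{v'}\gamma_{w'}'^{-1}\,\ell\mp\ell\,\gamma_v\gamma_w^{-1}\big\|\le2^{O(n)-Cn}.$$

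As $\tilde Q$ varies, this says that $\ell$ approximately solves a homogeneous linear system in four unknowns. The coefficients lie in a fixed number field and have height $2^{O(n)}$. By Liouville's inequality, each non-zero minor has absolute value at least $2^{-O(n)}$. Cramer's rule, applied to a maximal non-zero minor, gives an exact solution $X$ within $2^{O(n)-Cn}$ of $\ell$. For large $C$ and $n$, it is invertible.

All the elements $\gamma_v\gamma_w^{-1}$ thus belong to $\Gamma\cap X^{-1}\Gamma'X$. A cyclic subgroup of a free group has $O(n)$ elements of length $O(n)$. So there are $O(n)$ choices of $v$, and (R2) bounds the choices of $v'$. ∎

**Examples.** For the maps $f_a(x)=1/(a+x)$ on $[0,1]$, $1\le a\le N$, the past $\theta=(\dots,a_{-2},a_{-1})$ has
$$\mathcal Nk^\theta(x)=-\frac2{x+[a_{-1};a_{-2},\dots]} .$$
Different last digits give different values at every $x$. So the set of continued fractions with partial quotients at most $N$ is totally non-affine.

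The Julia set of $x^2+c$, with $c<-2$, is totally non-projective. Its inverse branches $\pm\sqrt{x-c}$ both have Schwarzian derivative $\frac38(x-c)^{-2}>0$. They preserve the plane slit along $\mathbb R\setminus(c,c^2+c)$, so each $\mathcal Sk^\theta$ is analytic on $(c,c^2+c)$. By positivity and the chain rule, it tends to $+\infty$ at $c$. Failure of total non-projectivity would give $\mathcal Sk^\theta(y)=\mathcal Sk^{\tilde\theta}(-y)$ on $(c,-c)$ for two pasts. This is impossible, since the right side is bounded near $y=c$.

**Proof of Theorem 1.** Propositions 2, 3 and 4 give $\rho=0$ in all four cases, for all invariant sets $A,A'$. By Theorem 2, $\sigma^*=\max\{0,d+d'-1\}$. Apply Lemma 1 to $f(x,x')=x-\phi(x')$ and $t=0$. ∎

**Proof of Corollary 1.** The set $A$ is bounded away from $0$ and invariant, so its partial quotients are bounded. The first statement follows from the first example and Theorem 1(a), with $K'$ defined by the maps $(x+j)/b$, $0\le j<b$.

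For the second statement, note that any invariant set is contained in one of finite type with almost the same dimension. Indeed, the maximum over charts of the number of words of level $n$ is submultiplicative. For fixed $n$, it does not change if we replace the set by the one defined by its words of a sufficiently large length.

So each exceptional $x$ lies in $A\cap B$ for one of countably many pairs of invariant sets of finite type with $HD(A)+HD(B)<1$. Each of these intersections has dimension zero. ∎

**Proof of Corollary 2.** By Lemma 1, the preimage in $A\times A'$ of an interval of length $\delta$ is covered by $O(\delta^{-\sigma^*-\varepsilon})$ squares of side $\delta$. Pulling back covers of $f(E)$ gives $HD(E)\le HD(f(E))+\sigma^*$, and $\sigma^*=\max\{0,d+d'-1\}$. The remaining statements follow because $f$ is Lipschitz on $A\times A'$ and $HD(A\times A')=d+d'$. ∎

## References

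[ARW] A. Algom, F. Rodriguez Hertz, Z. Wang, *Absolutely continuous convolutions and projections of fractal measures*, arXiv:2609.36035.

[Au] T. Austin, *A new dynamical proof of the Shmerkin–Wu theorem*, J. Mod. Dyn. 18 (2022).

[BKT] B. Bárány, I. Kolossváry, S. Troscheit, *On exponential separation of analytic self-conformal sets on the real line*, preprint (2025).

[Fa] K. Falconer, *Dimensions and measures of quasi self-similar sets*, Proc. Amer. Math. Soc. 106 (1989).

[Fu] H. Furstenberg, *Intersections of Cantor sets and transversality of semigroups*, in Problems in Analysis, Princeton Univ. Press, 1970, 41–59.

[GP] D. Gatzouras, Y. Peres, *Invariant measures of full dimension for some expanding maps*, Ergodic Theory Dynam. Systems 17 (1997).

[Ho] M. Hochman, *On self-similar sets with overlaps and inverse theorems for entropy*, Ann. of Math. 180 (2014).

[HS] M. Hochman, P. Shmerkin, *Local entropy averages and projections of fractal measures*, Ann. of Math. 175 (2012).

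[HSo] M. Hochman, B. Solomyak, *On the dimension of Furstenberg measure for $SL_2(\mathbb R)$ random matrix products*, Invent. Math. 210 (2017).

[JLLW] L. Jiang, B. Li, R. Li, Y. Wu, *Dimension drop for intersections of Cantor sets*, arXiv:2607.19813.

[Mo] C. G. Moreira, *Geometric properties of images of cartesian products of regular Cantor sets by differentiable real maps*, Math. Z. 303 (2023).

[MY] C. G. Moreira, J.-C. Yoccoz, *Stable intersections of regular Cantor sets with large Hausdorff dimensions*, Ann. of Math. 154 (2001).

[PS] Y. Peres, P. Shmerkin, *Resonance between Cantor sets*, Ergodic Theory Dynam. Systems 29 (2009).

[Ra] A. Rapaport, *Dimension of self-conformal measures associated to an exponentially separated analytic IFS on $\mathbb R$*, preprint (2024).

[Sh] P. Shmerkin, *On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions*, Ann. of Math. 189 (2019).

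[Su] D. Sullivan, *Differentiable structures on fractal-like sets, determined by intrinsic scaling functions on dual Cantor sets*, Proc. Sympos. Pure Math. 48 (1988).

[Us] S. Usuki, *The $L^q$ dimension of stationary measures for Möbius iterated function systems*, preprint (2025).

[Wu] M. Wu, *A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets*, Ann. of Math. 189 (2019).
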